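\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\wt}{\widetilde}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hilb}{\operatorname{Hilb}}

\title{On two embedding problems for smooth affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A smooth affine variety $X$ of dimension $d$ over an algebraically closed field embeds in $\A^{2d+1}$, and its embedding in $\A^{2d+2}$ is unique up to an automorphism. We ask whether these bounds can be lowered by one, as they can for smooth manifolds. For $d\geq 3$, in any characteristic, we prove the algebraic form of the strong Whitney theorem: $X$ embeds in $\A^{2d}$ if and only if its top Segre class vanishes. Thus the obstruction found by Bloch-Murthy-Szpiro in 1989 is the only one. Over $\Fp$, every such $X$ embeds in $\A^{2d}$, and its embedding in $\A^{2d+1}$ is unique. Over $\C$, we show that uniqueness in $\A^{2d+1}$ fails in every dimension.
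\end{abstract}

\maketitle

\section{Introduction}
Let $k$ be an algebraically closed field and $X=\Spec(A)$ a smooth irreducible affine variety of dimension $d$ over $k$. By an \emph{embedding} we always mean a closed embedding. This article treats two questions, one on the existence of embeddings of $X$ in affine space and one on their uniqueness.

\medskip

\noindent
{\bf 1. The strong Whitney problem:}
By results of Holme, Kaliman and Srinivas \cite{ho,ka,sr}, $X$ embeds in $\A^{2d+1}$. This is the analogue of the weak Whitney theorem. The strong Whitney theorem \cite{wh} embeds every smooth $d$-manifold in $\mathbb R^{2d}$, and it suggests the following.

\begin{question}\label{q1}
When does $X$ embed in $\A^{2d}$? In other words, when is the $k$-algebra $A$ generated by $2d$ elements?
\end{question}

Let $s_d(X)\in CH_0(X)$ be the top Segre class, that is, the component of degree $d$ of $c(T_X)^{-1}$. Bloch-Murthy-Szpiro found an obstruction.

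\begin{theorem}\cite{bms}
If $X$ embeds in $\A^{2d}$, then $s_d(X)=0$. For every $d\geq 1$ there is a smooth affine $d$-fold over $\C$ which does not embed in $\A^{2d}$.
\end{theorem}

Murthy \cite{mu} showed that $s_d(X)$ vanishes exactly when the module $\Omega_{A/k}$ is generated by $2d-1$ elements. This provides differential forms, but not functions. Later work of Kaliman and of Feller-van Santen extends the weak Whitney theorem to other targets, of dimension at least $2d+1$; see \cite{fs} and its introduction for a survey. As far as we know, the converse of the above obstruction has remained open. We prove it for $d\geq 3$ (see (\ref{main}) in the text).

\begin{theorem}\label{intro1}
Let $d\geq 3$. The following are equivalent.
\begin{enumerate}
\item $X$ embeds in $\A^{2d}$.
\item $s_d(X)=0$ in $CH_0(X)$.
\item The $A$-module $\Omega_{A/k}$ is generated by $2d-1$ elements.
\end{enumerate}
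\end{theorem}

This applies, for instance, to uniruled varieties and to complete intersections (\ref{examples}). Over $\Fp$ the strong Whitney theorem holds with no condition (see (\ref{fp})).

\begin{theorem}\label{intro2}
Every smooth affine variety of dimension $d\geq 3$ over $\Fp$ embeds in $\A^{2d}$.
\end{theorem}

\medskip

\noindent
{\bf 2. The uniqueness problem:}
Two embeddings $X\to\A^n$ are \emph{equivalent} if they differ by an automorphism of $\A^n$. By the theorem of Jelonek, Kaliman, Nori and Srinivas \cite{je,ka,sr}, any two are equivalent when $n\geq 2d+2$.

\begin{question}\label{q2}
Are any two embeddings of $X$ in $\A^{2d+1}$ equivalent?
\end{question}

The answer depends on the field (see (\ref{unique}) and (\ref{nonunique})).

\begin{theorem}\label{intro3}
\begin{enumerate}
\item If $k=\Fp$ and $d\geq 3$, any two embeddings of $X$ in $\A^{2d+1}$ are equivalent.
\item If $k=\C$, $d\geq 1$, and a smooth projective model of $X$ has geometric genus at least two, then $X$ has uncountably many inequivalent embeddings in $\A^{2d+1}$.
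\end{enumerate}
\end{theorem}

Our starting point is an idea of Das \cite{d}. He improved Mohan Kumar's bound on the number of generators of an ideal by one over $\Fp$. His method is to cut the problem down to a curve or a surface, where the obstructions vanish: over $\Fp$, affine curves have trivial $SK_1$, and projective modules with trivial determinant on affine surfaces are free. We apply this method to curves and surfaces in the Hilbert scheme of two points of $X$. The second fact then gives (\ref{intro2}) and the first gives (\ref{intro3})(1). Over a general field the obstruction on the surface need not vanish, and the main work is to construct a surface on which it does.

We also borrow from topology and analysis. The construction just mentioned is modelled on the Whitney trick \cite{wh}. Completing a finite map to an embedding by solving a problem on its double locus is the method of Eliashberg-Gromov \cite{eg}. The comparison of double points with ramification points goes back, for projective varieties, to Johnson \cite{jo}. The proof of (\ref{intro3})(2) combines the deleted product invariant of topology (see \cite{ha}) with Mumford's use of differential forms \cite{mum}.

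Like the Whitney trick, our positive results need $d\geq 3$. We do not know whether they hold for surfaces.

\section{Some preparatory results}
We begin with the results that we quote. The first is due to Das, and rests on work of Krishna-Srinivas \cite{ks} and of Swan.

\begin{theorem}\cite[2.3, 2.9]{d}\label{das}
Let $R$ be an affine algebra over $\Fp$.
\begin{enumerate}
\item If $\dim R=3$ and $\dim R/I\leq 1$, then $SL_2(R)\to SL_2(R/I)$ is surjective.
\item If $\dim R\leq 2$, then every projective $R$-module of constant rank with trivial determinant is free.
\end{enumerate}
\end{theorem}

\begin{theorem}\cite[Sections 2, 3]{mu}\label{murthy}
Let $d\geq 2$. The group $CH_0(X)$ is torsion-free. The ideal of a finite set of points whose sum is zero in $CH_0(X)$ is generated by $d$ elements. A projective $A$-module $P$ of rank $d$ with $c_d(P)=0$ has a free summand of rank one.
\end{theorem}

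The next statement replaces (\ref{das})(2) over a general field.

\begin{theorem}\label{torsion}
Let $T$ be an affine $k$-algebra of pure dimension two, and $P$ a projective $T$-module of rank two with trivial determinant. If $[P]-2$ is torsion in $K_0(T)$, then $P$ is free.
\end{theorem}

\begin{proof}
We may assume that $T$ is reduced. A general section of $P^*$ vanishes only at finitely many smooth points. Its Koszul complex shows that $[P]-2$ lies in the subgroup $F^2K_0(T)$ generated by smooth points. This group is torsion-free by Krishna \cite{kr}. So $P$ is stably free, and it is free by the cancellation theorem of Murthy-Swan \cite{ms}.
\end{proof}

We shall often argue \emph{by counting}, in the following sense. Let a constructible family $\cF$ of conditions be imposed on the points of an affine space $L$. Suppose that each condition is either impossible or of codimension at least $\rho$. Then the conditions satisfied by a general point of $L$ form a family of dimension at most $\dim\cF-\rho$. Negative dimension means that the family is empty. If $L$ is an infinite-dimensional affine space of sections of a coherent sheaf, we first pass to a finite-dimensional affine subspace with the same image in every fibre. Such a subspace exists by the Noetherian property.

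The next lemma is the standard argument behind the bounds $2d+1$ and $2d+2$. We need it for non-reduced schemes.

\begin{lemma}\label{proj}
Let $B$ be an affine $k$-algebra and $Y=\Spec(B)$. Let $m\geq\dim Y$, and let $V_1,\dots,V_m\subset B$ be finite-dimensional subspaces, each generating $B$.
\begin{enumerate}
\item A general $g\in V_1\times\dots\times V_m$ defines a finite morphism $Y\to\A^m$.
\item If also $m>\dim\Hilb^2(Y)$, then a general $g$ is an embedding, and any two embeddings of $Y$ in $\A^{m+1}$ are equivalent.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $Y$ is reduced. Each $V_i$ embeds $Y$ in an affine space. Let $\overline Y$ be the closure of $Y$ in the product of the corresponding projective spaces. The boundary $\overline Y\setminus Y$ has dimension less than $m$ and lies at infinity in every factor. Each $V_i$ is a linear system without base points on it, so general $g_1,\dots,g_m$ have no common zero there. Thus at every boundary point some $1/g_i$ is regular and vanishes. Hence $g$ is proper, and so finite.

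(2) A finite morphism is an embedding if and only if no fibre contains a subscheme of length two. Being constant on such a subscheme is one condition on each $g_i$, so the first assertion follows by counting. Let $f,f'$ be two embeddings in $\A^{m+1}$. After general linear changes of both, each tuple $(f'_1,\dots,f'_{i-1},f_{i+1},\dots,f_{m+1})$ generates $B$. Elementary automorphisms then replace $f_i$ by $f'_i$, for $i=1,\dots,m+1$ in turn.
\end{proof}

We use this to remove the assumption $\dim R=3$ from (\ref{das})(1).

\begin{corollary}\label{lift}
Let $R\to T$ be a surjection of affine $\Fp$-algebras with $\dim T\leq 1$. Then $SL_2(R)\to SL_2(T)$ is surjective.
\end{corollary}

\begin{proof}
A matrix in $SL_2(T)$ which is the identity modulo nilpotents is a product of elementary matrices, and so it lifts. We may therefore assume that $T$ is reduced. Let $\theta\in SL_2(T)$, and let $T'\subset T$ be the subalgebra generated by its entries. Then $Y=\Spec(T')$ is a reduced closed subscheme of the smooth threefold $SL_2$, of dimension at most one. Hence $\dim\Hilb^2(Y)\leq 2$, and (\ref{proj}) gives a surjection $R'\to T'$ from a polynomial ring in three variables. By (\ref{das}), $\theta$ lifts to $SL_2(R')$. Finally, the map $R'\to T$ factors through $R$.
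\end{proof}

\section{Double points and a criterion on surfaces}
Write $H_\ell=\Hilb^\ell(X)$ and $H=H_2$. For $\ell=2,3$, the scheme $H_\ell$ is smooth of dimension $\ell d$. We identify $g\in A^m$ with a morphism $X\to\A^m$. Let $H_\ell(g)$ be the closed set of those $W\in H_\ell$ on which $g$ is constant, that is, which lie in a fibre of $g$.

For a closed subscheme $Z\subset H$, let $\wt Z\subset Z\times X$ be the universal family. The direct image of $\cO_{\wt H}$ is an $\cO_H$-algebra $\cQ$, locally free of rank two. So $\cM=\cQ/\cO_H$ is a line bundle, and we have a natural $k$-linear map
$$\delta:A\longrightarrow\Gamma(H,\cM).$$
We give $H_2(g)$ the structure of the zero scheme of $\delta g_1,\dots,\delta g_m$. It is the relative Hilbert scheme of $g$, and it depends only on the subalgebra $k[g]$.

We shall use the following coordinates near a point $\zeta\in H$. Choose $t,y_1,\dots,y_{d-1}\in A$ which define an \'etale map near $\zeta$, with $t$ not constant on $\zeta$. Then $1,t$ is a local basis of $\cQ$. Write
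$$t^2=at+b,\qquad y_j=\alpha_j+\beta_jt\qquad\text{in }\cQ.$$
The functions $a,b,\alpha_j,\beta_j$ are \'etale coordinates on $H$. In the basis $\delta t$ of $\cM$,
\begin{equation}\label{coord}
\delta(t^2)=a,\quad \delta(t^3)=a^2+b,\quad \delta y_j=\beta_j,\quad \delta(ty_j)=\alpha_j+a\beta_j.
\end{equation}

Fix generators of $A$, and let $V\subset A$ be the space of polynomials of degree at most three in them. We may take $t$ and the $y_j$ linear in the generators. So by \eqref{coord}, $\delta(V)$ generates the $1$-jets of $\cM$ at every point. Also, $V$ maps onto $\cO(W)$ for every $W\in H_3$.

\begin{definition}
A closed subscheme $Z\subset H$ is \emph{neat} if $\wt Z\to X$ is an embedding. We write $K_Z$ for the kernel of $\delta:A\to\Gamma(Z,\cM)$. It is a subalgebra of $A$.
\end{definition}

\begin{lemma}\label{neat}
Let $Z$ be neat. Then $A\to\Gamma(Z,\cM)$ and $K_Z\to\cO(Z)$ are surjective. If $\delta h$ generates $\cM|_Z$, then $A=K_Z[h]$.
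\end{lemma}

\begin{proof}
The scheme $\wt Z$ is affine, hence so is $Z$. The map $A\to\cO(\wt Z)$ is surjective, $K_Z$ is the preimage of $\cO(Z)$, and $\Gamma(Z,\cM)=\cO(\wt Z)/\cO(Z)$. All the assertions follow.
\end{proof}

A finite $k$-scheme is \emph{curvilinear} if it embeds in $\A^1$. Such a scheme has only finitely many closed subschemes. A finite $g$ has curvilinear fibres exactly when $\dim\ker dg\leq 1$ at every point.

\begin{lemma}\label{fibre}
Let $g\in A^m$ be finite with curvilinear fibres, and let $Z=H_2(g)$.
\begin{enumerate}
\item The map $\wt Z\to X$ is finite, and $Z$ is affine. The fibre of $\wt Z$ over $x$ is curvilinear, of length one less than that of $g^{-1}(g(x))$.
\item If $H_3(g)=\emptyset$, then $Z$ is neat and $K_Z=k[g]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) As $Z$ is proper over $\A^m$, the map $\wt Z\to X$ is proper. Write $g^{-1}(g(x))=\Spec k[t]/(tF(t))$, with $x$ at $t=0$. The fibre of $\wt Z$ over $x$ parametrizes the divisors $t(t-s)$ of $tF(t)$. So it is $\Spec k[s]/(F(s))$, and (1) follows.

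(2) Neatness follows from (1). Put $S=k[g]$, $\mathfrak c=\operatorname{Ann}_S(A/S)$ and $T=S/\mathfrak c$. The fibres of $g$ have length at most two, so $A/S$ is locally cyclic. It is therefore an invertible $T$-module. Hence $A/\mathfrak c$ is locally free of rank two over $T$. It defines a morphism $\Spec(T)\to Z$, under which $\delta h$ pulls back to the class of $h$ in $A/S$. Thus $K_Z\subset S$. The other inclusion is clear.
\end{proof}

The next lemma keeps functions in general position even when they are subject to constraints.

\begin{lemma}\label{coset}
Let $K\subset A$ be a subalgebra with $A=K[h]$, and let $W\in H_3$.
\begin{enumerate}
\item For an element of $h+K$, being constant on $W$ is either impossible or a condition of codimension two.
\item If $u\in K$ is not constant on $W$, then some element of $h+K$ restricts to an element of $\cO(W)$ outside $k+ku$.
\end{enumerate}
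\end{lemma}

\begin{proof}
Let $K_W\subset\cO(W)$ be the image of $K$. If $K_W$ contains the image of $h$, then $K_W=\cO(W)$. This proves (1). If (2) failed, then $K_W$ would equal $k+ku$ and contain the image of $h$, which is impossible.
\end{proof}

\begin{definition}
A tuple $g\in A^{2d-2}$ is \emph{admissible} if it is finite with curvilinear fibres, $\dim H_2(g)\leq 2$, and $\dim H_3(g)\leq 1$.
\end{definition}

We can now reduce the existence of an embedding to a question on an affine surface.

\begin{theorem}\label{criterion}
Let $g$ be admissible and $\Sigma=H_2(g)$. Assume that $\cM|_\Sigma$ is generated by two sections. Then there are $h_1,h_2\in A$ such that $(g,h_1,h_2):X\to\A^{2d}$ is an embedding.
\end{theorem}

\begin{proof}
Let $\psi_1,\psi_2$ generate $\cM|_\Sigma$. For $c\in\cO(\Sigma)$, let $Z\subset\Sigma$ be the zero scheme of $\psi=\psi_2-c\psi_1$. Note that $\psi_1$ generates $\cM|_Z$.

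We claim that $Z$ is neat for general $c$. Let $\cF$ be the family of subschemes of length two in the fibres of $\wt\Sigma\to X$. By (\ref{fibre}), each fibre contains finitely many of them, and they occur only over those $x$ for which $g^{-1}(g(x))$ has length at least three. Since $\dim H_3(g)\leq 1$, we get $\dim\cF\leq 1$. Each $\omega\in\cF$ projects isomorphically to a subscheme of the affine scheme $\Sigma$. The condition $\omega\subset\wt Z$ is impossible if $\psi_1$ vanishes at a point of $\omega$. Otherwise it reads $c|_\omega=\psi_2/\psi_1$, and has codimension two. The claim follows by counting.

By (\ref{neat}), there is $h\in A$ with $\delta h=\psi_1$ on $Z$, and $A=K_Z[h]$. By (\ref{coset})(1) and counting, there is $h_1\in h+K_Z$ with $H_3(g,h_1)=\emptyset$. Then $Z'=H_2(g,h_1)$ is neat by (\ref{fibre}). It is the zero scheme of $\delta h_1$ on $\Sigma$, so it is disjoint from $Z$. Hence $\psi$ has no zero on $Z'$. By (\ref{neat}) again, there is $h_2\in A$ with $\delta h_2=\psi$ on $Z'$. Now $(g,h_1,h_2)$ is finite and $H_2(g,h_1,h_2)=\emptyset$, so it is an embedding.
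\end{proof}

\begin{corollary}\label{fp}
Let $k=\Fp$ and $d\geq 3$. Then $X$ embeds in $\A^{2d}$.
\end{corollary}

\begin{proof}
Let $g\in V^{2d-2}$ be general. It is finite by (\ref{proj}). Counting gives $\dim H_2(g)\leq 2$ and $\dim H_3(g)\leq 3d-2(2d-2)\leq 1$. The non-curvilinear members of $H_3$ form a family of dimension $3d-4$, so none lies in $H_3(g)$. Thus $g$ is admissible. By (\ref{das})(2), $\cM\oplus\cM^{-1}$ is free on $H_2(g)$, so $\cM$ is generated there by two sections. Apply (\ref{criterion}).
\end{proof}

\section{Results on Question \ref{q1} and their applications}
In this section $d\geq 3$, and $k$ is any algebraically closed field. We shall see that the obstruction in (\ref{criterion}) is, up to a factor, a zero-cycle representing $s_d(X)$. When this cycle is trivial on $X$, we must make it trivial on $\Sigma$. For this we choose a curve on which it is a principal divisor, and move $\Sigma$ until it contains that curve.

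Put $\kappa=2$ if $\operatorname{char}k\neq 2$, and $\kappa=1$ otherwise. Let $E\subset H$ be the locus of non-reduced subschemes. It is a smooth divisor, and it is the zero scheme of a section $e$ of $\cM^{-\kappa}$. Indeed, we take for $e$ the discriminant $a^2+4b$ of $\cQ$ if $\kappa=2$, and the trace $a$ if $\kappa=1$.

Let $\mathbb P(T_X)$ be the bundle of tangent lines, and $j:\mathbb P(T_X)\to E$ the natural bijection. It sends the line spanned by $\partial_t+\sum\beta_i\partial_{y_i}$ at the point $(t,y)$ to
\begin{equation}\label{jmap}
(a,b,\alpha,\beta)=(2t,\,-t^2,\,y-t\beta,\,\beta).
\end{equation}
So $j$ is finite and flat of degree $2/\kappa$. We have $j^*\cM=\cO(1)$ and $j^*\delta h=dh$.

Take a general $f\in V^{2d-1}$. It is finite, and $H_3(f)=\emptyset$ by counting. As $\delta(V)$ generates $1$-jets, Bertini's theorem shows that $D=H_2(f)$ is a smooth curve which meets $E$ transversally, say at $\zeta_1,\dots,\zeta_r$. Each $\zeta_i$ is a whole fibre of $f$. So their supports $x_1,\dots,x_r$ are distinct, and $df$ is injective at all other points. The zero scheme of $df$ on $\mathbb P(T_X)$ is $j^{-1}(D\cap E)$. By the definition of Segre classes \cite[3.1]{fu},
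\begin{equation}\label{segre}
s_d(X)=\frac{2}{\kappa}\sum_{i=1}^r[x_i].
\end{equation}

In the next three statements we assume that $s_d(X)=0$. If $r=0$, the curve $C$ in them is taken to be empty.

\begin{lemma}\label{curve}
There are a smooth closed curve $C\subset X$, a function $u\in\cO(C)$ with divisor $\sum x_i$, and a section $\xi$ of $T_X|_C$, with the following properties.
\begin{enumerate}
\item The map $f|_C$ is an embedding, and $f^{-1}(f(C))=C$ as sets.
\item The lines $k\xi(x)$ define an embedding $\sigma:C\to E$ with $\sigma(x_i)=\zeta_i$.
\item We have $df(\xi)=uv$ with $v\in\cO(C)^{2d-1}$. Here $v(x)\notin df(T_xC)$ for all $x\in C$, and $v(x_i)\notin df(T_{x_i}X)$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{segre} and (\ref{murthy}), the ideal of $\{x_1,\dots,x_r\}$ has $d$ generators $u_1,\dots,u_d$. Define $C$ by the equations $u_l=c_lu_d$ for $l<d$, with general $c_l\in V$. Put $u=u_d|_C$. At each $x_i$, the curve $C$ is smooth with a general tangent direction, and $u$ is a local parameter. Elsewhere $u$ does not vanish, and the equations read $c_l=u_l/u_d$. So $C$ is smooth by Bertini's theorem. As $d-1\geq 2$, counting shows that $C$ meets the curve $\wt D\subset X$ only at the $x_i$. It does not contain any $\zeta_i$. This proves (1).

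The normal bundle of $C$ has rank at least two. So there is a section $\xi$ with $\xi(x)\notin T_xC$ for all $x$, and with $\xi(x_i)$ in the direction of $\zeta_i$. The resulting map $\sigma$ is finite and injective. At $x\in C$, take coordinates $t,y$ vanishing at $x$ with $dy(\xi(x))=0$. By \eqref{jmap}, the tangent vector of $\sigma$ at $x$ has a non-zero $\alpha$-component. This proves (2).

As $df(\xi)$ vanishes at the $x_i$, it is divisible by $u$. Away from the $x_i$, assertion (3) holds because $df$ is injective. At $\zeta_i$, the derivative of $\delta f$ is injective on $T_{\zeta_i}E$, by transversality. It sends the vectors $\partial/\partial\beta_l$ to the vectors $\partial f/\partial y_l$, which span $df(T_{x_i}X)$. It sends the tangent vector of $\sigma$ to a multiple of $v(x_i)$. We have just seen that this tangent vector is independent of the $\partial/\partial\beta_l$. This proves (3).
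\end{proof}

We are free to compose $f$ with an automorphism of $\A^{2d-1}$. This changes neither the scheme $D$ nor the conclusions of (\ref{curve}).

By (\ref{curve}), $f+\epsilon v$ is an embedding of $Y=C\times\Spec k[\epsilon]/(\epsilon^2)$ in $\A^{2d-1}$. We get another one from an embedding of $C$ in $\A^{2d-2}$, by taking $\epsilon$ as the last coordinate. As $\dim\Hilb^2(Y)=2$, the two are equivalent by (\ref{proj}). So we may assume that $f=(\varphi,w)$, with $\varphi\in A^{2d-2}$ and
\begin{equation}\label{normal}
w|_C=0,\qquad v=(0,\dots,0,1).
\end{equation}
Thus $d\varphi(\xi)=0$ and $dw(\xi)=u$. In particular, $H_2(\varphi)$ contains $D$ and $\sigma(C)$. It remains to restore general position.

Let $X_0$ be the set of points other than the $x_i$ at which $w=0$ and $dw\neq 0$. It is smooth of dimension $d-1$, and it contains $C_0=C\setminus\{x_1,\dots,x_r\}$. Let $H^0$ be the variety of pairs $(x,\tau)$ with $x\in X_0$, $\tau\in T_xX$ and $dw(\tau)=1$. It is a smooth locally closed subscheme of $H$. In coordinates with $t=w$, it is given by $a=b=0$.

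\begin{lemma}\label{first}
Keeping \eqref{normal}, we may assume that the scheme $H^0\cap H_2(\varphi)$ is the disjoint union of $\sigma(C_0)$ and a finite scheme.
\end{lemma}

\begin{proof}
The map $d\varphi$ is injective on each tangent space of $X_0$. So $N=\cO_{X_0}^{2d-2}/d\varphi(T_{X_0})$ is a vector bundle of rank $d-1$. The class of $d\varphi(\tau)$, where $dw(\tau)=1$, is a well-defined section $\nu$ of $N$, and it vanishes on $C_0$. On $H^0$ we have $\delta\varphi=d\varphi(\tau)\,\delta w$. So $H^0\cap H_2(\varphi)$ is isomorphic to the zero scheme of $\nu$.

After a general linear change of $\varphi$, each coordinate vector $\varepsilon_l$ of $k^{2d-2}$ has the following properties.
\begin{enumerate}
\item[(i)] The projection along $\varepsilon_l$ embeds $\varphi(C)$.
\item[(ii)] $\varepsilon_l\notin d\varphi(T_xX_0)$ for all $x\in C_0$.
\item[(iii)] Only finitely many points of $X_0\setminus C_0$ are mapped into the cylinder $\varphi(C)+k\varepsilon_l$.
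\end{enumerate}
Indeed, (i) follows from (\ref{proj}). The vectors excluded in (ii) form a set of dimension at most $d<2d-2$. For (iii), note that $\varphi(x)\neq\varphi(x')$ for $x\in X_0\setminus C_0$ and $x'\in C$, by (\ref{curve})(1). The direction of $\varphi(x)-\varphi(x')$ gives a map from a variety of dimension $d$ to $\mathbb P^{2d-3}$, and the fibre over a general point is finite.

Let $I_l$ be the ideal of the projected curve in (i), in the polynomial ring on the coordinates other than the $l$-th. By (i) and (ii), the cylinder is smooth, and its preimage in $X_0$ has tangent space $T_xC$ at each $x\in C_0$. So by (iii), $I_l$ generates the ideal sheaf $\mathcal I$ of $C_0$ in $X_0$, away from a finite set disjoint from $C_0$.

Choose $q_l\in I_l$, and replace $\varphi_l$ by $\varphi_l+wq_l(\varphi)$, for $l=1,\dots,2d-2$ in turn. These are elementary automorphisms, and their composite adds $wq(\varphi)$ to $\varphi$ modulo $w^2$. It preserves \eqref{normal}, $X_0$ and $N$, and it replaces $\nu$ by $\nu+\sum q_l(\varphi)\varepsilon_l$. The added sections generate $\mathcal IN$ away from a finite set disjoint from $C_0$.

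Take the $q_l$ general. As the rank of $N$ is $\dim X_0$, the new section has finitely many zeros outside $C_0$. Its derivative along $C_0$ maps the normal bundle of $C_0$ in $X_0$, of rank $d-2$, to $N$. Failure of injectivity at a given point is a condition of codimension two. By counting it occurs nowhere, and so the zero scheme equals $C_0$ near $C_0$.
\end{proof}

\begin{proposition}\label{surface}
There is an admissible $g$ with $k[g,w]=k[f]$, such that $D$ and $\sigma(C)$ lie in the smooth locus of $\Sigma=H_2(g)$.
\end{proposition}

\begin{proof}
Let $R$ be a non-zero polynomial with $R(\varphi,w)=0$, and fix $n>\max(4,\deg R)$. For general $c_2,c_3,c_4\in k^{2d-2}$, put
$$g=\varphi+c_2w^2+c_3w^3+c_4w^4+(w^n,w^{n^2},\dots,w^{n^{2d-2}}).$$
Then $k[g,w]=k[f]$, and $\Sigma$ contains $D$ and $\sigma(C)$. As in Nagata's proof of Noether normalization, $R$ yields a monic equation for $w$ over $k[g]$. So $g$ is finite. We check the other properties in three steps.

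\smallskip

\noindent
\emph{Step 1. The fibres are curvilinear.} We have $\ker dg\cap\ker dw=\ker df$. So $\dim\ker dg\leq 1$ away from the $x_i$. At $x_i$ we have $dg=d\varphi$. If this kills $\tau$, then $df(\tau)$ is a multiple of $v(x_i)$ by \eqref{normal}, hence zero by (\ref{curve})(3). So the kernel at $x_i$ is the line $\zeta_i$.

\smallskip

\noindent
\emph{Step 2. The dimension bounds.} Put $K=k[w^2,w^3]$. Let $B\subset H$ be the set of those $\zeta$ on which $\varphi$ and all elements of $K$ are constant. If $w$ is constant on $\zeta\in B$, then $\zeta\in D$. Otherwise \eqref{coord}, with $t=w$, gives $a=b=0$. Then $\zeta$ is not supported at any $x_i$ by Step 1, so it lies in $H^0\cap H_2(\varphi)$. By (\ref{first}), $\dim B\leq 1$.

Let $\ell\in\{2,3\}$ and $W\in H_\ell$. The image of $K$ in $\cO(W)$ is spanned by $1,w^2,w^3,w^4$. If this image is all of $\cO(W)$, then $W\in H_\ell(g)$ is a condition of codimension $(\ell-1)(2d-2)$ on $(c_2,c_3,c_4)$. By counting, such members of $H_\ell(g)$ form a family of dimension at most $2$ if $\ell=2$, and at most $4-d\leq 1$ if $\ell=3$.

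Any other $W\in H_\ell(g)$ contains a subscheme of length two on which $K$ is constant. That subscheme belongs to $B$. So $W$ is one of the finitely many subschemes of the fibre of $g$ through a member of $B$. These $W$ form a family of dimension at most one. Hence $g$ is admissible.

\smallskip

\noindent
\emph{Step 3. Smoothness.} The $2d-1$ sections $\delta g,\delta w$ cut out the smooth curve $D$ in $H$. Their derivatives are therefore independent along $D$, and $\Sigma$ is smooth there.

Let $\zeta\in\sigma(C_0)$, and use coordinates with $t=w$. For $i\geq 4$ we have $\delta(w^i)\in(a,b)^2$. So by \eqref{coord}, the derivative of $\delta g$ at $\zeta$ is
$$d(\delta\varphi)+c_2\,da+c_3\,db\ :\ T_\zeta H\longrightarrow k^{2d-2}.$$
By (\ref{first}), its restriction to $T_\zeta H^0=\{da=db=0\}$ has a one-dimensional kernel. The image of this restriction is thus a hyperplane, independent of $c_2,c_3,c_4$. Surjectivity fails only if $c_2$ and $c_3$ both lie in prescribed translates of that hyperplane. This condition has codimension two, while $\zeta$ moves in a curve. By counting, $\Sigma$ is smooth along $\sigma(C_0)$.
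\end{proof}

We can now answer Question \ref{q1}.

\begin{theorem}\label{main}
Let $X=\Spec(A)$ be a smooth affine variety of dimension $d\geq 3$ over an algebraically closed field $k$. The following are equivalent:
\emph{(1)} $X$ embeds in $\A^{2d}$; \emph{(2)} $s_d(X)=0$; \emph{(3)} $\Omega_{A/k}$ is generated by $2d-1$ elements.
\end{theorem}

\begin{proof}
The implications $(1)\Rightarrow(3)\Rightarrow(2)$ are known from \cite{bms,mu}, and we recall the argument. Assume (1), and let $P$ be the conormal module. As $CH^d(\A^{2d})=0$, the self-intersection formula gives $c_d(P)=0$. By (\ref{murthy}), $P\simeq P'\oplus A$. By Bass's cancellation theorem \cite{ba}, $\Omega_{A/k}\oplus P'\simeq A^{2d-1}$, and (3) holds. If (3) holds, then $c(T_X)^{-1}$ is the total Chern class of a bundle of rank $d-1$, and (2) follows.

Now assume (2). Take $g$ and $\Sigma$ as in (\ref{surface}), and put $T=\cO(\Sigma)$ and $M=\Gamma(\Sigma,\cM)$. The affine scheme $\Sigma$ is cut out by $2d-2$ equations in $H$, so it has pure dimension two. On $\Sigma$, the section $(\delta w,e)$ of $M\oplus M^{-\kappa}$ has as its zero scheme $D\cap E$. This consists of the reduced smooth points $\zeta_i$. The Koszul complex gives
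$$(1-[M]^{-1})(1-[M]^{\kappa})=\sum_i[k(\zeta_i)]\quad\text{in }K_0(T).$$

The curve $\sigma(C)$ is closed in $\Sigma$ and lies in its smooth locus. So $\cO(C)$ is a $T$-module of finite projective dimension. The exact sequence
$$0\longrightarrow\cO(C)\stackrel{u}{\longrightarrow}\cO(C)\longrightarrow\bigoplus_ik(\zeta_i)\longrightarrow 0$$
shows that the right side above is zero.

Put $\gamma=[M]-1$. As $\dim T=2$, we have $\gamma^3=0$ \cite[Chapter IX]{ba}. So the left side equals $-\kappa\gamma^2$, while $[M\oplus M^{-1}]-2=\gamma^2$. By (\ref{torsion}), $M\oplus M^{-1}$ is free. Thus $M$ is generated by two elements, and (1) follows from (\ref{criterion}).
\end{proof}

\begin{corollary}\label{examples}
Let $d\geq 3$. Then $X$ embeds in $\A^{2d}$ if it is uniruled, or if its tangent bundle is stably trivial. The second case includes all smooth complete intersections in affine spaces.
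\end{corollary}

\begin{proof}
In the second case $c(T_X)=1$. In the first, a general point of $X$ lies on an affine rational curve, so its class is zero. General points generate $CH_0(X)$, and hence this group vanishes. Apply (\ref{main}).
\end{proof}

\section{Results on Question \ref{q2}}
Given an embedding $f$, we call $W\in H_3$ \emph{collinear} if $1$ and the entries of $f$ do not span $\cO(W)$.

\begin{lemma}\label{collinear}
Every embedding $f:X\to\A^{2d+1}$ is equivalent to one whose collinear subschemes form a family of dimension at most $d$.
\end{lemma}

\begin{proof}
For $i=1,\dots,2d+1$ in turn, replace $f_i$ by a general element of $f_i+K$, where $K$ is generated by the other entries. Let $\cF_i\subset H_3$ be the set of those $W$ on which $1,f_1,\dots,f_i$ do not span $\cO(W)$. By (\ref{coset})(1) and counting, $\dim H_3(f_1,\dots,f_i)\leq 3d-2i$. By (\ref{coset})(2), a member of $\cF_{i-1}$ outside $H_3(f_1,\dots,f_{i-1})$ lies in $\cF_i$ only under a non-trivial condition on $f_i$. By induction, $\dim\cF_i\leq 3d+1-i$. Take $i=2d+1$.
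\end{proof}

\begin{theorem}\label{unique}
Let $k=\Fp$ and $d\geq 3$. Any two embeddings $f,f':X\to\A^{2d+1}$ are equivalent.
\end{theorem}

\begin{proof}
Apply (\ref{collinear}) to $f$ and to $f'$, and then make general linear changes of both. By (\ref{proj}), each tuple
$$f^{(i)}=(f'_1,\dots,f'_i,f_{i+1},\dots,f_{2d+1})$$
is an embedding. It suffices to show that $f^{(i-1)}$ and $f^{(i)}$ are equivalent.

Let $g$ consist of $2d-1$ of their common entries. Then $g$ is finite by (\ref{proj}), and $Z=H_2(g)$ has dimension at most one. The condition $W\in H_3(g)$ has codimension $4d-2>3d$ if $W$ is collinear for neither embedding. It has codimension at least $2d-1>d$ otherwise. By counting, $H_3(g)=\emptyset$. By (\ref{neat}) and (\ref{fibre}), $K_Z=k[g]$ maps onto $T=\cO(Z)$.

After permuting coordinates, write the two embeddings as $(g,h_1,h_2)$ and $(g,h'_1,h'_2)$. Put $M=\Gamma(Z,\cM)$. The pairs $(\delta h_1,\delta h_2)$ and $(\delta h'_1,\delta h'_2)$ define two surjections $T^2\to M$. Each is the first component of an isomorphism $T^2\simeq M\oplus M^{-1}$ of determinant one. So they differ by a matrix in $SL_2(T)$.

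By (\ref{lift}), this matrix lifts to a matrix of determinant one over the polynomial ring in the first $2d-1$ coordinates. The lift acts on the last two coordinates and defines an automorphism of $\A^{2d+1}$. After applying it, $\delta h_l=\delta h'_l$ on $Z$ for $l=1,2$. Then $h_l-h'_l\in K_Z=k[g]$, and two elementary automorphisms finish the proof.
\end{proof}

Over $\C$ the bound $2d+2$ cannot be improved, in any dimension.

\begin{theorem}\label{nonunique}
Let $k=\C$ and $d\geq 1$. Assume that a smooth projective compactification $\overline X$ of $X$ carries two linearly independent regular $d$-forms $\omega,\omega'$. Then $X$ has uncountably many inequivalent embeddings in $\A^{2d+1}$.
\end{theorem}

\begin{proof}
Put $n=2d+1$ and $U=X\times X\setminus\Delta$. We use Rost's Chow groups $A^i(-,K_n)$ with coefficients in Milnor $K$-theory \cite{ro}. They are contravariant on smooth varieties, homotopy invariant, and have localization sequences. The group $G=A^{2d}(U,K_n)$ is the quotient of $\bigoplus_{z\in U(\C)}\C^*$ by the tame symbols from curves in $U$. We write its generators as $[z,c]$.

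\smallskip

\noindent
\emph{Step 1. An invariant.} By localization, the boundary map
$$A^{n-1}(\A^n\times\A^n\setminus\Delta,K_n)\longrightarrow CH^0(\Delta)=\mathbb Z$$
is an isomorphism. So every automorphism of $\A^n$, acting diagonally, acts trivially on the left side. A generator $\theta$ is given by the unit $z_n-z'_n$ on the subvariety where $z_i=z'_i$ for all $i<n$. For an embedding $f$, the class $\lambda(f)=(f\times f)^*\theta\in G$ depends only on the equivalence class of $f$. If $f=(g,w)$, and $g(x)-g(x')$ vanishes transversally on $U$, then
\begin{equation}\label{lambda}
\lambda(f)=\sum_{(x,x')\in U,\ g(x)=g(x')}\big[(x,x'),\,w(x)-w(x')\big].
\end{equation}

\smallskip

\noindent
\emph{Step 2. A homomorphism on $G$.} Let $X,\overline X,V,\omega,\omega'$ be defined over a countable algebraically closed subfield $k_0$. Put $\eta=\mathrm{pr}_1^*\omega\wedge\mathrm{pr}_2^*\omega'$. A complex point $z$ of $\overline X\times\overline X$ gives a form $z^*\eta\in\Omega^{2d}_{\C/k_0}$. This is zero if $z\notin U$, since $z$ then lies in a $k_0$-subvariety of dimension less than $2d$. We claim that
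$$\rho[z,c]=z^*\eta\wedge d\log c$$
defines a homomorphism $\rho:G\to\Omega^{2d+1}_{\C/k_0}$.

Let $Y$ be the smooth projective model of a curve in $U$, and let $\phi_1,\phi_2\in\C(Y)^*$. At $z\in Y$, the form $\eta\wedge d\log\phi_1\wedge d\log\phi_2\in\Omega^{2d+2}_{\C(Y)/k_0}$ has residue $z^*\eta\wedge d\log\partial_z\{\phi_1,\phi_2\}$, up to a fixed sign. Here $\partial_z$ is the tame symbol. By the residue theorem for absolute K\"ahler forms (see \cite[Section 2]{ru}), the residues of such a form on $Y$ add up to zero in $\Omega^{2d+1}_{\C/k_0}$. The points outside $U$ contribute nothing, and the claim follows.

\smallskip

\noindent
\emph{Step 3. The embeddings.} The triples $(g,x,x')\in V^{2d}\times U$ with $g(x)=g(x')$ form a vector bundle over $U$. As $\delta(V)$ generates $1$-jets, the projection of this bundle to $V^{2d}$ is \'etale somewhere, hence dominant. Choose a complex point $(g,x,x')$ of the bundle which is generic over $k_0$. Then both $g$ and $(x,x')$ are generic over $k_0$. So $g$ is finite, $H_3(g)=\emptyset$, and $H_2(g)$ is finite, reduced and disjoint from $E$. Thus $(g,w)$ is an embedding as soon as $w$ separates finitely many disjoint pairs of points, one of which is $\{x,x'\}$.

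For $c\in\C^*$, choose such a function $w_c$ with $w_c(x)=c$ and $w_c(x')=0$, and with values independent of $c$ on the other pairs. Let $\iota$ exchange the two factors of $U$. By \eqref{lambda},
$$\rho\big(\lambda(g,w_c)-\lambda(g,w_{c'})\big)=(x,x')^*(\eta+\iota^*\eta)\wedge d\log(c/c').$$
The form $\eta+\iota^*\eta$ is non-zero, because $\omega$ and $\omega'$ are independent. So the right side is non-zero whenever $c/c'$ is transcendental over the countable field $k_0(x,x')$. The embeddings $(g,w_c)$ therefore fall into uncountably many classes.
\end{proof}

\end{document}
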